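\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\cE{\mathcal E}
\def\dist{\mathsf{dist}}
\def\eps{\varepsilon}

\begin{document}
\title{The second phase transition of the contact process on transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the contact process with infection rate $\lambda$ on an arbitrary infinite transitive graph and on its finite subgraphs. Let $\lambda_2$ be the critical value for local survival. We prove that the transition at $\lambda_2$ is sharp on both sides. First, if $\lambda<\lambda_2$, then the matrix of infection probabilities decays exponentially in time as an operator on $\ell^2$, and the extinction time on balls is logarithmic in their volume. Second, if $\lambda>\lambda_2$, then the extinction time on balls is exponential in their volume and asymptotically exponentially distributed, and the complete convergence theorem holds on the infinite graph. It follows that every local limit of balls has survival threshold $\lambda_2$, which answers a question of Benjamini.
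\end{abstract}

\section{Introduction}
Let $G=(V,E)$ be a graph with degrees at most $d$. The contact process on $G$ with infection rate $\lambda>0$ is the Markov process on subsets of $V$ with generator
$$\mathcal Lf(A)=\sum_{x\in A}[f(A\setminus\{x\})-f(A)]+\lambda\sum_{x\in A}\sum_{y\sim x}[f(A\cup\{y\})-f(A)].$$
The vertices in the current set are called infected. We write $\xi^A_t$ for the process started from $A$, and
$$\tau_A=\inf\{t:\xi^A_t=\varnothing\},\qquad p_t(x,y)=\P[y\in\xi_t^{\{x\}}].$$
For a finite subgraph $H$, $\tau_H$ is the extinction time of the process on $H$ started from full occupancy. Background can be found in \cite{Li}.

The process survives if $\P[\tau_{\{x\}}=\infty]>0$. It survives locally if, with positive probability, $x$ is infected at arbitrarily large times. On an infinite connected graph these properties have critical values $0<\lambda_1\le\lambda_2<\infty$. The two values coincide on $\Z^d$ and differ on homogeneous trees of degree at least three.

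A basic problem is to determine how these transitions are reflected in the extinction times of finite graphs increasing to $G$. For boxes of $\Z^d$, the extinction time is logarithmic in the volume below the critical value and exponential above it; see \cite[Section I.3]{Li}. For trees, the answer is due to Stacey and to Cranston, Mountford, Mourrat and Valesin.

\begin{theorem}[\cite{St,CMMV}]\label{thm:tree}
Let $\mathbb T_n$ be the $b$-ary tree of height $n$, where $b\ge2$, and let $\lambda_2$ refer to the infinite tree. If $\lambda<\lambda_2$, then $\tau_{\mathbb T_n}/n$ converges in probability to a positive constant. If $\lambda>\lambda_2$, then $\log\E[\tau_{\mathbb T_n}]/|\mathbb T_n|$ converges to a positive constant, and $\tau_{\mathbb T_n}/\E[\tau_{\mathbb T_n}]$ converges to the exponential distribution of mean 1.
\end{theorem}

The proofs on $\Z^d$ use reflections and the Euclidean block construction of \cite{BG90}. Those on trees use disjoint isomorphic subtrees. For general connected graphs of bounded degree, exponential extinction times are known when $\lambda>\lambda_1(\Z)$ \cite{MMVY}, a condition which ignores the geometry of the graph.

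In this paper we show that the threshold is $\lambda_2$ on every transitive graph. Unless stated otherwise, \emph{$G$ is infinite, connected, locally finite and vertex-transitive}. We make no assumption on growth, amenability or unimodularity.

\begin{theorem}\label{thm:log}
If $\lambda<\lambda_2$, there exist $c,C\in(0,\infty)$ such that, for any finite subgraphs $H_n$ of $G$ with $|H_n|\to\infty$,
$$\lim_{n\to\infty}\P\big[c\log|H_n|<\tau_{H_n}<C\log|H_n|\big]=1.$$
\end{theorem}

This follows from a sharpness theorem which does not need transitivity. We write $\|\cdot\|$ for the operator norm on $\ell^2(V)$.

\begin{theorem}\label{thm:sharp}
Let $G$ be any graph of bounded degree. Assume that $\sup_{x,y}p_t(x,y)\to0$ as $t\to\infty$ when the infection rate is $\lambda'$. Then, for every $\lambda<\lambda'$, there exist $c,C\in(0,\infty)$ such that
$$\|p_t\|\le Ce^{-ct}\qquad\text{for all }t\ge0.$$
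If $G$ is transitive, this bound holds for every $\lambda<\lambda_2$.
\end{theorem}

On transitive graphs, exponential decay was known for $\lambda<\lambda_1$ \cite{BG91,AJ}. On homogeneous trees it was extended up to $\lambda_2$ by Lalley \cite{La}. The analogue of the last assertion for Bernoulli percolation is the equality of the $\ell^2$ boundedness threshold of \cite{Hu} with the uniqueness threshold, which to our knowledge is open.

We turn to $\lambda>\lambda_2$. Some condition on the subgraphs is now needed, since paths have threshold $\lambda_1(\Z)$. Call a subgraph \emph{$R$-thick} if it is induced by the $R$-neighbourhood of a finite connected set. Every ball of radius at least $R$ is $R$-thick.

\begin{theorem}\label{thm:exp}
If $\lambda>\lambda_2$, there exist $R,c,C\in(0,\infty)$ such that, for any $R$-thick subgraphs $H_n$ with $|H_n|\to\infty$:
\begin{itemize}
\item[(a)] $c|H_n|\le\log\E[\tau_{H_n}]\le C|H_n|$ for $n$ large enough;
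\item[(b)] $\tau_{H_n}/\E[\tau_{H_n}]$ converges to the exponential distribution of mean 1;
\item[(c)] for any $\alpha>0$ and $n$ large enough, the process on $H_n$ satisfies $\P[\tau_A>\alpha\E[\tau_{H_n}]]\ge ce^{-\alpha}$ for every non-empty $A$.
\end{itemize}
\end{theorem}

The proof also gives the long-time behaviour on $G$ itself. Let $\bar\nu$ be the upper invariant measure, that is, the limit law of $\xi^V_t$.

\begin{theorem}\label{thm:cc}
If $\lambda>\lambda_2$, then complete convergence holds: for every $A\subseteq V$, the law of $\xi^A_t$ converges weakly to
$$\P[\tau_A=\infty]\,\bar\nu+\P[\tau_A<\infty]\,\delta_\varnothing .$$
If $G$ has exponential growth, then there is no local survival at $\lambda_2$.
\end{theorem}

Complete convergence was proved for $\Z^d$ in \cite{BG90}. For homogeneous trees, both assertions are due to Zhang \cite{Zh}; see also \cite{SS98}. For general transitive graphs, Salzano and Schonmann \cite{SS97} showed that local survival leaves exactly two extremal invariant measures.

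Benjamini \cite[Question 2]{Be} asked whether a Benjamini--Schramm limit of the balls of a Cayley graph $G$ has survival threshold $\lambda_2(G)$. The answer is positive.

\begin{corollary}\label{cor:ben}
If $H_\infty$ is a subsequential Benjamini--Schramm limit of balls of $G$ with radii tending to infinity, then $\lambda_1(H_\infty)=\lambda_2(G)$ almost surely.
\end{corollary}

Unlike Theorem \ref{thm:tree}, our results do not assert that $\tau_{H_n}/\log|H_n|$ or $\log\E[\tau_{H_n}]/|H_n|$ converges. We also do not treat extinction times at $\lambda=\lambda_2$.

\subsection*{Organization of the paper}
Section \ref{sec:graph} collects standard tools. Theorems \ref{thm:log} and \ref{thm:sharp} are proved in Section \ref{sec:sub}, and the remaining results in Section \ref{sec:super}. The Appendix contains a contour estimate.

Section \ref{sec:sub} follows the strategy of Menshikov \cite{Me}: bound the gaps between pivotal points, then iterate a differential inequality. His bound on the gaps uses the survival probability, which is not small above $\lambda_1$. The new step is a covariance estimate that replaces it by the point-to-point probability $p_t(x,y)$. Section \ref{sec:super} is organized in levels, as in \cite{CMMV}. It combines a sharp threshold theorem with small increases of the parameter at successive scales. Related ideas have been used for the contact process in \cite{vdB} and for percolation on transitive graphs in \cite{CMT}.

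\section{Graphical construction and duality}\label{sec:graph}
We use a symmetric parametrization. Under $\P_\sigma$, where $\sigma\in\mathbb R$, each vertex carries a Poisson process of \emph{recovery marks} with rate $e^{-\sigma}$, and each oriented edge a Poisson process of \emph{arrows} with rate $e^{\sigma}$, all independent. An \emph{infection path} is a right-continuous trajectory in $V$ which avoids recovery marks and jumps only along arrows. We write $(x,s)\to(y,t)$ if such a path joins these two points, and set $\xi^A_t=\{y:A\times\{0\}\to(y,t)\}$.

This is the contact process with $\lambda=e^{2\sigma}$, up to a constant change of time scale that does not affect our theorems. We put $\sigma_2=\frac12\log\lambda_2$. The process \emph{restricted} to a set uses only the paths that stay in that set.

Let $p_t(A,B)=\P_\sigma[\xi^A_t\cap B\ne\varnothing]$; we add a superscript $\sigma$ when needed. It is non-decreasing in $\sigma$. Time reversal gives the duality relation $p_t(A,B)=p_t(B,A)$, and the Markov property gives
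\begin{equation}\label{eq:mult}
\max_z p_s(x,z)p_t(z,y)\le p_{s+t}(x,y)\le\sum_zp_s(x,z)p_t(z,y).
\end{equation}
In particular, $p_t(x,y)^2\le p_{2t}(x,x)$. The expected number of infection paths of duration $t$ from a given point with exactly $k$ jumps is at most $(de^\sigma t)^k/k!$. Hence there is $C_0$ such that
\begin{equation}\label{eq:speed}
\E[\text{number of such paths with at least $k$ jumps}]\le e^{-k}\qquad\text{if }k\ge C_0t.
\end{equation}

We will often change time. Let $\psi$ be an increasing piecewise linear map with slopes in $[e^{-\eps},e^\eps]$. The image under $\psi$ of the construction with parameter $\sigma$ has arrow rates at most $e^{\sigma+\eps}$ and recovery rates at least $e^{-\sigma-\eps}$. It is therefore dominated by the construction with parameter $\sigma+\eps$. In particular,
\begin{equation}\label{eq:dil}
\xi^A_{t'}\text{ under }\P_{\sigma+\eps}\text{ stochastically dominates }\xi_t^A\text{ under }\P_\sigma\quad\text{if }|\log(t'/t)|\le\eps.
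\end{equation}

We use the following standard facts; see \cite{BG91,Li,LP}.
\begin{itemize}
\item \emph{Harris' inequality.} Events that are increasing in the arrows and decreasing in the marks are positively correlated.
\item \emph{The BK inequality.} The probability that two connections occur along disjoint paths is at most the product of their probabilities. This also holds for paths confined to a given space-time region.
\item \emph{Mecke's formula.} An expected sum over Poisson points equals the integral, against the intensity, of the expectation with that point inserted.
\item \emph{Russo's formula.} For a connection event $\cE$ in a finite graph, $\partial_\sigma\P_\sigma[\cE]$ is the expected number of Poisson points whose deletion changes $I_\cE$. Equivalently, it is the integral against the intensity of the probability that inserting a point changes $I_\cE$.
\end{itemize}

\subsection*{Summary of notation}
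We fix a vertex $o$. We write $|A|$ for cardinality, $I$ for indicator functions, $\dist$ for graph distance, and $B(A,r)$ for the set of vertices within distance $r$ of $A$. Braces around singletons are omitted. All values of $\sigma$ lie in a fixed compact interval. The positive constants $c,C$ may change from line to line. They may depend on $G$, on this interval and on quantities that have been fixed, but never on a finite subgraph.

\section{Subcritical and intermediate regimes}\label{sec:sub}
In this section $G$ is any graph of bounded degree. Define
$$\eta(s)=\eta_\sigma(s)=\sup\{p^\sigma_t(x,y):t\ge s,\ x,y\in V\}.$$

\begin{lemma}\label{lem:gap}
Consider the process on a finite connected subgraph of $G$. For vertices $x,y$ and $t>0$, let $\mathsf n=1+\partial_\sigma\log p_t(x,y)$, computed in this subgraph. Then
\begin{align}
\mathsf n&\ge c\,\big(\eta(s)^{1/2}+s/t\big)^{-1}\qquad\text{for all }s\ge1,\label{eq:gap1}\\
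\mathsf n&\ge c\,t\,\Big(1+\int_0^\infty v\,\eta(v)\,dv\Big)^{-1}.\label{eq:gap2}
\end{align}
\end{lemma}
\begin{proof}
Let $\cE=\{(x,0)\to(y,t)\}$ and $\Q=\P_\sigma[\,\cdot\mid\cE]$. On $\cE$, let $Z_u$ be the set of positions at time $u$ of the infection paths from $(x,0)$ to $(y,t)$. Call $u$ a \emph{cut time} if $|Z_u|=1$, and let $\mathsf c_u$ be the Lebesgue measure of the cut times in $[0,u]$. A \emph{gap} is a maximal interval containing no cut time. Define the random measure
$$\Pi(dv)=\delta_t(dv)+e^{-\sigma}I\{v\text{ is a cut time}\}\,dv+\sum_{v'}\delta_{v'}(dv),$$
where the sum is over the times of the arrows whose deletion destroys $\cE$. By Russo's formula, $\E_\Q[\Pi([0,t])]=\mathsf n$. In particular, $\E_\Q[\mathsf c_t]\le C\mathsf n$.

For $s>0$ and $J\le\infty$, let $N_{s,J}$ count the gaps that are longer than $s$ and start at a time $u$ with $\mathsf c_u\le J$. We claim that
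\begin{equation}\label{eq:key}
\E_\Q[N_{s,J}]\le de^\sigma\,\E_\Q\Big[\int_0^tI\{u\text{ is a cut time},\ \mathsf c_u\le J\}\int_{[u+s,t]}\eta(v-u)\,\Pi(dv)\,du\Big].
\end{equation}

A gap starts at the time $u$ of an arrow from some $z$ to some $z'$, with $Z_{u-}=\{z\}$ and $Z_u=\{z,z'\}$. If this arrow is deleted, then $Z_u=\{z\}$ and $\mathsf c_u$ is unchanged. By Mecke's formula, the expected total number of gaps under $\Q$ is thus at most $de^\sigma\E_\Q[\mathsf c_t]\le C\mathsf n$.

Suppose the gap is longer than $s$. Cut the time axis at the Poisson points, so that the paths realizing $\cE$ form a finite directed graph. No single vertex of this graph separates $Z_u$ from $Z_{u+s}$, since it would give a cut time. By Menger's theorem, the following event occurs:
\begin{center}
$\mathcal D$: there are paths from $(z,u)$ and from $(z',u)$ to $(y,t)$ that are disjoint during $[u,u+s]$.
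\end{center}
By Mecke's formula again, \eqref{eq:key} will follow once we show, for fixed $u<t-s$ and $z\sim z'$, that
\begin{equation}\label{eq:key2}
\P[Z_u=\{z\},\ \mathsf c_u\le J,\ \mathcal D]\le\E\Big[I\{Z_u=\{z\},\ \mathsf c_u\le J\}\int_{[u+s,t]}\eta(v-u)\,\Pi(dv)\Big].
\end{equation}

Reveal the construction up to time $u$, and then the space-time set reached from $(\xi^x_u\setminus\{z\})\times\{u\}$ up to time $t$. Let $D$ be the complement of this set in $V\times[u,t]$. Conditionally on what has been revealed, the marks in $D$ and the arrows starting in $D$ are still Poisson. The event $\{Z_u=\{z\},\mathsf c_u\le J\}$ is the intersection of $\{(z,u)\to(y,t)\text{ inside }D\}$ with a revealed event, on which $(y,t)\in D$. We work on that revealed event. There, no path from $D^c$ reaches $(y,t)$.

For $w\in\{z,z'\}$ and $v\in[u+s,t]$, let $M_v^w$ be the conditional probability that $(w,u)\to(y,t)$ inside $D$, given also the Poisson points after time $v$. This is the probability that $(w,u)$ is connected inside $D$ to $X_v\times\{v\}$, where $X_v=\{w':(w',v)\to(y,t)\}$ is held fixed. By the BK inequality, the conditional probability of $\mathcal D$ is at most $\E[M^z_{u+s}M^{z'}_{u+s}]$.

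As $v$ decreases from $t$, both $M^z$ and $M^{z'}$ are bounded martingales of finite variation, which jump only at Poisson points. Hence
$$\E[M^z_{u+s}M^{z'}_{u+s}]=M^z_tM^{z'}_t+\E\Big[\sum_{u+s<v<t}\Delta M_v^z\,\Delta M^{z'}_v\Big].$$
We have $M^{z'}_t\le\eta(t-u)$. A Poisson point changes $X_v$ by at most one vertex, so $|\Delta M^{z'}_v|\le\eta(v-u)$. The right-hand side is therefore at most
$$\eta(t-u)M_t^z+\E\Big[\sum_{u+s<v<t}\eta(v-u)\,|\Delta M^z_v|\Big].$$
Now $|\Delta M^z_v|$ is the conditional probability that deleting the point at time $v$ changes whether $(z,u)\to(y,t)$ inside $D$. On $\{Z_u=\{z\}\}$, the paths realizing this connection are exactly the portions after time $u$ of the paths realizing $\cE$. So arrows contribute the sum of atoms in $\Pi$. By Mecke's formula, marks contribute its absolutely continuous part. The first term accounts for $\delta_t$. This proves \eqref{eq:key2}, and hence \eqref{eq:key}.

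With $J=\infty$, \eqref{eq:key} gives $\E_\Q[N_{s,\infty}]\le C\mathsf n\int_s^\infty\eta$. Since $t=\mathsf c_t+\int_0^\infty N_{s,\infty}\,ds$, we obtain \eqref{eq:gap2}.

With $J=\eta(s)^{-1/2}$, it shows that the $\Q$-probability of a gap longer than $s$ is at most
$$\Q[\mathsf c_t>J]+\E_\Q[N_{s,J}]\le C\mathsf n/J+CJ\eta(s)\mathsf n\le C\mathsf n\,\eta(s)^{1/2}.$$
If there is no such gap, then $t\le\mathsf c_t+s\cdot(\text{number of gaps})$. By Markov's inequality, this has probability at most $C\mathsf ns/t$. The two bounds add up to at least 1, which gives \eqref{eq:gap1}.
\end{proof}

\begin{proposition}\label{prop:decay}
If $\eta_\sigma(s)\to0$ as $s\to\infty$, then $\eta_{\sigma'}$ decays exponentially for every $\sigma'<\sigma$.
\end{proposition}
\begin{proof}
We integrate the inequalities of Lemma \ref{lem:gap} in the parameter, use that $\eta$ is monotone in the parameter, and let the subgraph increase to $G$. Let $\eps=(\sigma-\sigma')/3$.

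Suppose that $\eta_\rho(s)\le g$ for some $\rho\in[\sigma-\eps,\sigma]$ and $s\ge1$. For $t\ge sg^{-1/2}$, \eqref{eq:gap1} gives $\mathsf n\ge cg^{-1/2}$ at parameters below $\rho$. If $g$ is small enough, it follows that
$$\eta_{\rho-g^{1/4}}(sg^{-1/2})\le\exp(-cg^{-1/4}+g^{1/4})\le g^2.$$
Take $g_0$ small, with $g_k=g_0^{2^k}$ satisfying $\sum_kg_k^{1/4}\le\eps$. Take $s_0\ge1$ with $\eta_\sigma(s_0)\le g_0$, and put $s_{k+1}=s_kg_k^{-1/2}$. By induction, $\eta_{\sigma-\eps}(s_k)\le g_k$ for all $k$. Since $s_{k+1}\le s_0/g_k$, we get $\eta_{\sigma-\eps}(s)\le s_0/s$ for all $s$.

Next, \eqref{eq:gap1} with $s=t^{1/2}$ gives $\mathsf n\ge ct^{1/4}$ below $\sigma-\eps$, so that $\eta_{\sigma-2\eps}(t)\le C\exp(-ct^{1/4})$. Finally, \eqref{eq:gap2} gives $\mathsf n\ge ct$ below $\sigma-2\eps$, so that $\eta_{\sigma'}(t)\le Ce^{-ct}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
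By Proposition \ref{prop:decay}, we may assume that $\eta(s)\le Ce^{-cs}$. It is enough to bound $\|p_t\|$ uniformly over finite subgraphs. Take $T$ large and $K=\lceil T^{1/2}\rceil$. Let $q(x,y)$ be the probability that $(x,0)\to(y,T)$ by a path with at most $C_0T$ jumps. The matrix $q$ is symmetric, and $\|p_T-q\|\le e^{-C_0T}$ by \eqref{eq:speed}.

Fix $x$ and $k$. Call a sequence $\mathbf z=(z_0,\dots,z_k)$ with $z_0=z_k=x$ \emph{realized} if, for each $j$, there is a path with at most $C_0T$ jumps from $(z_{j-1},(j-1)T)$ to $(z_j,jT)$. The expected number of realized sequences is $q^k(x,x)$. Fix a Borel total order on trajectories. For realized $\mathbf z$, choose the first such path for each $j$, and let $\gamma_{\mathbf z}$ be their concatenation.

A \emph{detour} of a trajectory $\gamma$ over time $s$ is an infection path which leaves $\gamma$ at a time $u\le s$ and first rejoins it at a time $v>s$. It is \emph{long} if it has more than $K$ jumps in $(u,v)$. Call $\mathbf z$ \emph{lean} if it is realized and $\gamma_{\mathbf z}$ has no long detour over any of the times $T,2T,\dots,(k-1)T$. We claim that
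\begin{equation}\label{eq:lean}
\P[\mathbf z\text{ is lean}]\ge2^{-k}\,\P[\mathbf z\text{ is realized}].
\end{equation}

Let $\P^\gamma$ be the law of the construction with the arrows of $\gamma$ inserted and the marks on $\gamma$ removed. By Mecke's formula, the conditional law given $\gamma_{\mathbf z}=\gamma$ is $\P^\gamma$ conditioned on no earlier trajectory being available. This event is decreasing, and so is the absence of long detours. By Harris' inequality, it suffices to show that a long detour over $jT$ has $\P^\gamma$-probability at most $1/2$.

A detour begins either at a jump of $\gamma$ or at an arrow leaving $\gamma$. It ends either at a jump of $\gamma$ or at an arrow entering $\gamma$. In each interval $[iT,(i+1)T]$, the expected number of such points is at most $CT$. Between its endpoints, a detour uses neither the inserted arrows nor the removal of marks. Two given points at time distance $r$ are joined by a path with more than $K$ jumps with probability at most $Ce^{-c(r+K)}$: use \eqref{eq:speed} if $r\le K/C_0$, and the bound on $\eta$ otherwise. Summing over endpoints with Mecke's formula gives the bound $CT^2e^{-cK}$, which is at most $1/2$ for large $T$. This proves \eqref{eq:lean}.

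Suppose that $\mathbf z$ and $\mathbf z'$ are both lean and $z_j\ne z_j'$. On the maximal interval around $jT$ where $\gamma_{\mathbf z}$ and $\gamma_{\mathbf z'}$ differ, each is a detour of the other. So $\dist(z_j,z_j')\le2K+2$. There are thus at most $(d+1)^{(2K+2)k}$ lean sequences, and none unless $(x,0)\to(x,kT)$. With \eqref{eq:lean}, this gives
$$q^k(x,x)\le\big(2(d+1)^{2K+2}\big)^k\,Ce^{-ckT}.$$
Summing over $x$ and letting $k\to\infty$ along even integers, we get $\|q\|\le2(d+1)^{2K+2}e^{-cT}$. Hence $\|p_T\|\le1/2$ for a large $T$ independent of the subgraph. By \eqref{eq:mult}, $\|p_{s+t}\|\le\|p_s\|\|p_t\|$, and path counting gives $\|p_s\|\le e^{Cs}$. The bound follows.

If $G$ is transitive and $\lambda<\lambda'<\lambda_2$, then $p_t(x,y)^2\le p_{2t}(o,o)\to0$ at rate $\lambda'$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log}]
For the process on a finite subgraph $H$,
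\begin{equation}\label{eq:avg}
\P[\tau_H>t]\le\sum_{x\in H}\P[\tau_x>t]\le\sum_{x,y\in H}p_t(x,y)\le C|H|e^{-ct}.
\end{equation}
For the lower bound, if $c$ is small, then with probability tending to 1 some vertex of $H_n$ has no recovery mark before time $2c\log|H_n|$.
\end{proof}

\section{Supercritical regime}\label{sec:super}
From now on $G$ is transitive. The proof has four levels.
\begin{itemize}
\item In level 1 we find a finite set which reinfects itself with probability close to 1 at some large deterministic times. We have no control on these times.
\item In level 2 we repeatedly combine copies of this set, until the failure probability is smaller than a large negative power of the time scale.
\item In level 3 we make it small compared with the inverse volume of the region used, which may be exponential in the time scale.
\item In level 4 we compare with oriented percolation along a tour of the subgraph.
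\end{itemize}

Copies of a set cannot be made independent without being placed too far apart to infect each other. The next lemma is our substitute for independence.

\begin{lemma}\label{lem:conc}
Let $f$ be a bounded increasing function of finite sets, and let $f_s(A)=\E_\sigma[f(\xi^A_s)]$. Assume that $f_s(A\cup\{z\})-f_s(A)\le\Lambda$ for all $A$, $z$ and $s\le t$. Then, for $\eps>0$ and $a=\eps/\Lambda$,
$$\E_{\sigma+\eps}\big[e^{-af(\xi_t^A)}\big]\le e^{-af_t(A)}.$$
\end{lemma}
\begin{proof}
Let $\mathcal L_\sigma$ be the generator and $g(s,A)=e^{-af_{t-s}(A)}$. We have $\partial_sf_s=\mathcal L_\sigma f_s$. For each transition from $A$, let $h\in[0,\eps]$ be $a$ times the absolute change in $f_{t-s}$. Then
$$\frac{(\partial_s+\mathcal L_{\sigma+\eps})g}{g}=e^\sigma\sum_{\text{infections}}\big[h-e^\eps(1-e^{-h})\big]+e^{-\sigma}\sum_{\text{recoveries}}\big[e^{-\eps}(e^h-1)-h\big].$$
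Every term is non-positive, since $1-e^{-h}\ge he^{-h}$ and $e^h-1\le he^h$. So $g(s,\xi^A_s)$ is a bounded supermartingale under $\P_{\sigma+\eps}$.
\end{proof}

\subsection{Level 1: reinfection at deterministic times}
We begin with a standard consequence of local survival.

\begin{lemma}\label{lem:loc}
Assume local survival at $\sigma$. For every $\delta>0$ there is $k$ such that, for all finite sets $A,S$ with $|A|\ge k$,
$$\P_\sigma[\xi^A_t\supseteq S\text{ for some }t]>1-\delta.$$
\end{lemma}
\begin{proof}
On the event that $o$ is infected at arbitrarily large times, almost surely every finite set is fully infected at arbitrarily large times. By L\'evy's zero-one law, this event has probability greater than $1-\delta/2$ from some finite initial set. The same then holds from every ball of some radius $\rho$. A large set contains many vertices whose balls of radius $\rho$ are disjoint. Each of them fills its ball at time 1, using paths inside the ball, independently and with probability bounded below.
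\end{proof}

We will use Bourgain's sharp threshold theorem in the following form.

\begin{theorem}[{\cite{Bo}; see also \cite[Section 10.5]{OD}}]\label{thm:bourgain}
For all $K,\delta>0$ there exist $j,\beta>0$ with the following property. Let $f$ be a $\{0,1\}$-valued function of finitely many i.i.d.\ variables with values in a finite set. Assume that $\mathrm{Var}(f)\ge\delta$ and $\sum_i\E[\mathrm{Var}_i(f)]\le K$, where $\mathrm{Var}_i$ is the variance in the $i$th variable. Then conditioning some set of at most $j$ variables on some values changes the mean of $f$ by at least $\beta$.
\end{theorem}

\begin{proposition}\label{prop:hold}
Let $\alpha(\sigma)=\sup_{A\text{ finite}}\limsup_{t\to\infty}p^\sigma_t(A,A)$. If $\sigma>\sigma_2$, then $\limsup_tp_t^\sigma(o,o)>0$ and $\alpha(\sigma)=1$.
\end{proposition}
\begin{proof}
If $p^\sigma_t(o,o)\to0$, then $\eta_\sigma\to0$. By Proposition \ref{prop:decay}, the expected time for which $o$ is infected would then be finite at some parameter above $\sigma_2$, contradicting local survival. This proves the first assertion.

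So $\alpha$ is positive and non-decreasing on $(\sigma_2,\infty)$. If it is not identically 1, fix $\sigma>\sigma_2$ at which it is differentiable and $\alpha:=\alpha(\sigma)\in(0,1)$. We will contradict Theorem \ref{thm:bourgain}.

Let $v>0$ be small and $L=v^{-2}$. Choose a finite $A$ with $\limsup_tp_t^{\sigma-3v}(A,A)>\alpha(\sigma-3v)-v$. Choose a finite $A'\supseteq A$ with $\P_{\sigma+3v}[\xi^A_L\subseteq A']\ge1-v$. Then choose $t\ge4L$ such that
$$p_t^{\sigma-3v}(A,A)>\alpha(\sigma-3v)-v,\qquad p_s^{\sigma+3v}(A',A')\le\alpha(\sigma+3v)+v\quad\text{for }s\ge t-L.$$
Restrict the process to a finite subgraph so large that the first inequality still holds. Let $\cE=\{\xi^A_t\cap A\neq\varnothing\}$ and $P(\rho)=\P_\rho[\cE]$. There is $K$, independent of $v$, such that
\begin{equation}\label{eq:flat}
|P(\rho)-\alpha|\le Kv\qquad\text{for }|\rho-\sigma|\le3v.
\end{equation}
Hence $P'(\sigma_v)\le K$ for some $\sigma_v\in[\sigma-v,\sigma+v]$. We work under $\P_{\sigma_v}$. We will show that, for each fixed $j$,
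\begin{equation}\label{eq:global}
\text{inserting any $j$ arrows or marks changes $\P_{\sigma_v}[\cE]$ by $o(1)$, uniformly, as }v\to0.
\end{equation}

\emph{Randomizing the inserted points.} Let $\theta\in(0,1)$. Cut $[0,t]$ into equal cells of length between $\theta/2$ and $\theta$, and each cell into $j$ equal parts. Move the $i$th inserted point, in chronological order, to a uniform time in the $i$th part of its cell. This preserves the order of the inserted points.

Outside an event of probability $Cj\theta$, no Poisson point shares both a cell and a vertex with an inserted point. In that case the moves change no connection between the ends of a time interval containing these cells. Moreover, the law of the resulting configuration, restricted to that case, has density at most $(Cj/\theta)^j$ with respect to $\P_{\sigma_v}$.

For a point $e$, let $\mathcal I(e)$ be the probability that inserting $e$ changes $I_\cE$. Inserting the moved points one by one, we see that the change in \eqref{eq:global} is at most $Cj^2\theta+j(Cj/\theta)^j\sup_e\mathcal I(e)$. It is thus enough to prove that $\sup_e\mathcal I(e)\to0$. Let $s$ be the time of $e$.

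\emph{Points far from the ends.} Suppose that $s\in[L-1,t-L+1]$ and $e$ is an arrow. If $|s'-s|\le vL/4$, there is a time change with slopes in $[e^{-v},e^v]$ which fixes $0$ and $t$ and sends $s$ to $s'$. So, for $\rho\in[\sigma+2v,\sigma+3v]$, the $\P_\rho$-probability of $\cE$ with the same arrow inserted at time $s'$ is at least
$$P(\sigma_v)+\mathcal I(e)\ge P(\rho)+\mathcal I(e)-2Kv.$$
Russo's formula gives $P'(\rho)\ge cvL(\mathcal I(e)-2Kv)$. Integrating over $\rho$ and using \eqref{eq:flat}, we get $\mathcal I(e)\le Cv$. If $e$ is a mark, the same argument applies with $\rho\in[\sigma-3v,\sigma-2v]$ and the comparisons reversed.

\emph{Points near the ends.} By duality, we may assume that $s\le L-1$. Let $\varphi=p_{t-L}(\xi^A_L,A)$. Its mean is at least $\alpha-Kv$, and $\varphi\le\alpha+Cv$ outside an event of probability $v$. Hence $\E|\varphi-\alpha|\le Cv$. By the randomization above, $\E|\varphi-\alpha|\le C\theta+Cv/\theta$ after $e$ is inserted. In both cases the mean of $\varphi$ is the probability of $\cE$. Since insertion changes $I_\cE$ in only one direction, taking $\theta=v^{1/2}$ gives $\mathcal I(e)\le Cv^{1/2}$. This proves \eqref{eq:global}.

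\emph{Conclusion.} Divide $[0,t]$ into steps of length $h$. For each vertex and step, take an independent variable which places a mark with probability $e^{-\sigma_v}h$, an arrow to each given neighbour with probability $e^{\sigma_v}h$, and otherwise nothing. Within a step, the vertices act in a fixed order, and arrows leaving the subgraph are ignored. Let $f$ be the indicator of $\cE$ in this model, and let $h\to0$ with $v$ fixed.

The mean of $f$ tends to $P(\sigma_v)$. The sum $\sum_i\E[\mathrm{Var}_i(f)]$ is at most the expected number of placed points whose deletion changes $f$, which tends to $P'(\sigma_v)\le K$. Conditioning on $j$ variables amounts, up to a uniformly vanishing error, to inserting at most $j$ points. For small $v$, \eqref{eq:global} therefore contradicts Theorem \ref{thm:bourgain}, applied with $K+1$ and $\delta=\alpha(1-\alpha)/2$.
\end{proof}

\subsection{Level 2: a set of configurations with high return probability}
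Let $S$ be a finite set and $\mathcal G$ an increasing family of non-empty subsets of $S$. Call $A$ \emph{good} if $A\cap S\in\mathcal G$. For $t\ge1$, we say that $(S,\mathcal G)$ is a \emph{$(t,\gamma,\delta)$-nucleus} at $\sigma$ if, under $\P_\sigma$:
\begin{itemize}
\item[(N1)] $\P[\xi^A_s\text{ is good}]\ge1-\delta$ for all good $A$ and all $s\in[t,2t]$;
\item[(N2)] $\P[\xi^o_s\text{ is good for some }s\le t]\ge\gamma$;
\item[(N3)] there is $s_0\le t$ such that $p_{s_0}(o,x)\ge\gamma$ for all $x\in S$.
\end{itemize}
These properties persist when $\sigma$ increases. Splitting $[0,s]$ into $\lfloor s/t\rfloor$ equal parts, we get from (N1) that
\begin{equation}\label{eq:stay}
\P[\xi^A_s\text{ is good}]\ge1-\delta s/t\qquad\text{for all good $A$ and all }s\ge t.
\end{equation}
For each vertex $x$, fix an automorphism sending $o$ to $x$. Transporting the nucleus by it gives a set $S_x$ and a notion of \emph{$x$-good} configuration. By (N3) and duality, every $x$-good configuration infects $x$ at time $s_0$ with probability at least $\gamma$.

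\begin{lemma}\label{lem:base}
If $\sigma>\sigma_2$, there is $\gamma>0$ such that, for every $\delta>0$, there is a $(t,\gamma,\delta)$-nucleus at $\sigma$ for some $t$.
\end{lemma}
\begin{proof}
Fix $\sigma'=\sigma-\eps\in(\sigma_2,\sigma)$. We make the following choices at parameter $\sigma'$. Let $\beta$ be the probability of local survival from $o$, and let $0<b<\limsup_tp_t(o,o)$. Put $\gamma=\beta b/2$.

Given $\delta$, take $k$ from Lemma \ref{lem:loc}. By Proposition \ref{prop:hold}, there is a finite $A_0$ with $\limsup_tp_t(A_0,A_0)>1-\delta/k$. Let $S$ be the union of $k$ disjoint images of $A_0$ under automorphisms, and let $\mathcal G$ consist of the subsets of $S$ with at least $k$ elements. Then
\begin{equation}\label{eq:u}
\P_{\sigma'}[\xi^S_u\text{ is good}]\ge1-\delta\qquad\text{for arbitrarily large }u.
\end{equation}
Choose $T$ such that $S$ is fully infected at some time before $T$ with probability at least $1-\delta$ from each set in $\mathcal G$, and with probability at least $\beta/2$ from $o$. Choose $s_0\ge1$ with $p^{\sigma'}_{s_0}(o,o)>b$ and $s_0-T\ge e^{-\eps}s_0$. Finally, choose $u\ge s_0$ as in \eqref{eq:u}.

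Now work at $\sigma$. Wait until $S$ is fully infected and apply \eqref{eq:dil} to the remaining time. This gives $p_{s_0}(o,x)\ge\gamma$ for all $x\in S$. It also shows that a good set is good at any given time in $[u,(1+\eps)u]$ with probability at least $1-2\delta$.

Let $t=\lceil1/\eps\rceil u$. Each $s\in[t,2t]$ is a sum of at most $2\lceil1/\eps\rceil$ such times. So we have a $(t,\gamma,4\lceil1/\eps\rceil\delta)$-nucleus, and $\delta$ was arbitrary.
\end{proof}

\begin{lemma}\label{lem:step}
The following holds for all large enough integers $m$ and all $t\ge1$. If there is a $(t,m^{-1},m^{-15})$-nucleus at $\sigma$, then there is a $(10m^{11}t,\,m^{-4},\,e^{-m/10})$-nucleus at $\sigma+1/m$.
\end{lemma}
\begin{proof}
Write $\delta=m^{-15}$ and $N=m^2$.

\emph{Placing the copies.} Call two distinct vertices $x,y$ \emph{linked} if $p^\sigma_s(x,y)\ge m^{-6}$ for some $s\le6t$. Neighbours in $G$ are linked, and by \eqref{eq:speed} each vertex is linked to finitely many others. The graph of links is thus infinite, connected and locally finite. Take a geodesic $x_1=o,x_2,\dots,x_N$ in it, so that $x_i$ and $x_j$ are linked exactly when $|i-j|=1$.

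We claim that
\begin{equation}\label{eq:load}
\sum_{i=1}^Np^\sigma_s(z,S_{x_i})\le3\qquad\text{for all }z\in V,\ s\le2t.
\end{equation}
Indeed, if the $i$th term is at least $m^{-2}$, then $p_{s+s_0}(z,x_i)\ge m^{-3}$ by (N3). If this holds for two indices $i$ and $j$, then $p_{2s+2s_0}(x_i,x_j)\ge m^{-6}$, so $|i-j|=1$. There are thus at most two such terms, and the others add up to at most 1.

We also have, for $u\in[10t,20t]$,
\begin{equation}\label{eq:link}
\P_\sigma[\xi^A_u\text{ is $x_j$-good}]\ge m^{-8}/2\qquad\text{if $A$ is $x_i$-good and }|i-j|=1.
\end{equation}
To see this, infect $x_i$, then infect $x_j$, then apply (N2). This takes time at most $8t$ and has probability at least $m^{-8}$. Conclude with \eqref{eq:stay}.

Let $F(A)$ be the number of indices $i$ for which $A$ is $x_i$-good. The new nucleus consists of $S'=\bigcup_iS_{x_i}$ and its subsets with $F\ge N/2$. Put $k=m^{11}$ and $t'=10kt$.

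\emph{A drift estimate.} Let $a=1/(4m)$. We claim that, for $u\in[10t,20t]$,
\begin{equation}\label{eq:drift}
\E_{\sigma+1/m}\big[e^{-aF(\xi^A_u)}\big]\le
\begin{cases}e^{-a(F(A)+m^{-8}/4)}&\text{if }0<F(A)<N,\\ e^{-a(N-1)}&\text{if }F(A)=N.\end{cases}
\end{equation}
In the first case, choose $j$ such that $A$ is not $x_j$-good but is good for an adjacent index. In the second case, choose any $j$. Let $b=u/10\in[t,2t]$. For $0\le l\le10$, define
$$f^l(B)=\P_\sigma[\xi^B_{u-lb}\text{ is $x_j$-good}]+(1-\delta)^{10-l}\,\big|\{i\ne j:B\text{ is $x_i$-good}\}\big|.$$
Then $f^{10}=F$, and $\E_\sigma[f^l(\xi^B_b)]\ge f^{l-1}(B)$ by (N1). By \eqref{eq:load}, each $f^l$ satisfies the hypothesis of Lemma \ref{lem:conc} on $[0,b]$ with $\Lambda=4$. Ten applications of that lemma bound the left-hand side of \eqref{eq:drift} by $e^{-af^0(A)}$.

In the first case, $f^0(A)\ge F(A)-10N\delta+m^{-8}/2$ by \eqref{eq:link}. In the second case, $f^0(A)\ge N-10N\delta$. This proves \eqref{eq:drift}.

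\emph{Property (N1).} Let $s\in[t',2t']$, $u=s/k$ and $F_l=F(\xi^A_{lu})$, where $F_0\ge N/2$. Let $l_0$ be the first $l$ with $F_l=0$. Iterating \eqref{eq:drift} gives
\begin{align*}
\P[l_0\le k]\le\E[e^{-aF_{k\wedge l_0}}]&\le e^{-aN/2}+ke^{-a(N-1)},\\
\E[e^{-aF_k}\,I\{l_0>k\}]&\le e^{-akm^{-8}/4}+ke^{-a(N-1)}.
\end{align*}
Here $aN=m/4$ and $akm^{-8}/4=m^2/16$. By Markov's inequality, $\P[F_k<N/2]\le e^{-m/10}$ for large $m$.

\emph{Properties (N2) and (N3).} Start from $o$ and observe the process at multiples of $10t$. It is $x_1$-good at time $10t$ with probability at least $1/(2m)$. During the next $\lfloor k/2\rfloor$ steps, the probability that some index passes from good to not good is at most $10kN\delta=10m^{-2}$. By \eqref{eq:link}, at each step with $0<F<N$ a new index becomes good with conditional probability at least $m^{-8}/2$.

Since $km^{-8}=m^3$ is much larger than $N$, we have $F=N$ at time $s_1=10t(1+\lfloor k/2\rfloor)$ with probability at least $1/(4m)$. This gives (N2). Two applications of the old property (N3) then give $p_{s_1+2s_0}(o,x)\ge1/(4m^3)\ge m^{-4}$ for all $x\in S'$.
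\end{proof}

\begin{corollary}\label{cor:nuc}
If $\sigma>\sigma_2$, then for arbitrarily large $m$ there is a $(t,m^{-1},m^{-40})$-nucleus at $\sigma$ with $t\le m^5$.
\end{corollary}
\begin{proof}
Fix $\sigma'\in(\sigma_2,\sigma)$. Take $m_0$ large, with $m_j=m_0^{4^j}$ satisfying $\sum_j1/m_j\le\sigma-\sigma'$. Lemma \ref{lem:base} gives a $(t_0,m_0^{-1},m_0^{-40})$-nucleus at $\sigma'$. Iterating Lemma \ref{lem:step} gives $(t_j,m_j^{-1},m_j^{-40})$-nuclei at parameters at most $\sigma$, with $t_j\le m_j^3t_{j-1}$. Hence $t_j\le t_0m_j^4$, which is at most $m_j^5$ for large $j$.
\end{proof}

\subsection{Level 3: blocks along a tour}
Fix $\sigma>\sigma_2$ and take a nucleus from Corollary \ref{cor:nuc}, with $m$ large. In this subsection, constants do not depend on $m$. Put
$$r=m^9,\qquad M=m^{10},\qquad T_1=4m^3t,\qquad T=6rM^2T_1.$$

\begin{lemma}\label{lem:unit}
Let $A$ be $x$-good, and let $y=x$ or $y\sim x$. The process started from $A\cap S_x$ and restricted to $B(x,r)$ is $y$-good at time $T_1$ with probability at least $1-m^{-36}$.
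\end{lemma}
\begin{proof}
First ignore the restriction. By \eqref{eq:stay}, the process is $x$-good at all multiples of $3t$ up to $3m^3t$, except with probability $3m^{-37}$. From an $x$-good configuration, it infects $x$, then $y$, and becomes $y$-good within time $3t$ with probability at least $cm^{-2}$. The probability that $m^3$ such attempts are made and all fail is at most $e^{-cm}$. After a success, the process is $y$-good at time $T_1$ except with probability $4m^{-37}$.

By (N3) and \eqref{eq:speed}, $S_x\subseteq B(x,m^6)$. Since $T_1\le4m^8$, \eqref{eq:speed} shows that the process leaves $B(x,r)$ before time $T_1$ with probability at most $(d+1)^{m^6}e^{-r/2}$. The sum of these errors is at most $m^{-36}$.
\end{proof}

Let $W$ be a finite connected set with $|W|\ge M|B(o,2r)|$. Walking around a spanning tree of $W$ gives a nearest-neighbour sequence $(w_i)_{i\in\Z}$ of period $n=2(|W|-1)$. In each period it visits every vertex of $W$ at least once and at most $d$ times.

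For each $i$, scan $w_i,w_{i+1},\dots$ and select every vertex at distance greater than $2r$ from all those already selected. Stop when $M$ vertices have been selected, and call this set $P_i$. The scan takes at most $\ell=dM|B(o,2r)|$ steps.

Each selected vertex other than $w_i$ is at distance exactly $2r+1$ from an earlier one. Adding the corresponding geodesics to $P_i$ gives a connected set $\bar P_i\ni w_i$ with at most $3rM$ vertices. Define
$$D_i=B(\bar P_{i-1}\cup\bar P_i\cup\bar P_{i+1},\,r)\subseteq B(\{w_{i-1},\dots,w_{i+\ell+1}\},\,3r).$$
We have $|D_i|\le9rM|B(o,r)|$, and each vertex lies in $D_j$ for at most $d(\ell+3)|B(o,3r)|$ indices $j\in\{1,\dots,n\}$. Hence there is $\Delta\le e^{Cr}$, independent of $W$, such that
\begin{equation}\label{eq:Delta}
\text{each $D_i$ meets at most $\Delta$ of the sets }D_1,\dots,D_n.
\end{equation}
We say that $A$ \emph{occupies} $i$ if $A$ is $x$-good for at least $M/2$ vertices $x\in P_i$.

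\begin{proposition}\label{prop:block}
If $A$ occupies $i$, then the process started from $A\cap D_i$ and restricted to $D_i$ occupies both $i-1$ and $i+1$ at time $T$ with probability at least $1-2^{-M}$.
\end{proposition}
\begin{proof}
Fix $j=i\pm1$, and let $\theta=6rM^2m^{-36}=6m^{-7}$. Divide $[0,T]$ into $M$ rounds, each made of $6rM$ steps of length $T_1$.

Suppose the configuration is $x$-good at a multiple of $T_1$. Say that $x$ \emph{holds} if the process restricted from then on to $B(x,r)$ is $x$-good at all later multiples of $T_1$ up to $T$. By Lemma \ref{lem:unit}, this fails with probability at most $\theta$. Given the configuration, these events are independent for distinct $x\in P_i$, and likewise for distinct $x\in P_j$, because the balls are disjoint. So some $x\in P_i$ holds from time 0, except with probability $\theta^{M/2}$.

Call a round \emph{successful} if at its end the configuration is $y$-good for every $y\in P_j$. Any $x\in P_i$ and $y\in P_j$ are joined in $\bar P_i\cup\bar P_j$ by a walk of $6rM$ steps, with pauses allowed. By Lemma \ref{lem:unit}, a round that starts $x$-good for some $x\in P_i$ is therefore successful with probability at least $1-\theta$. So the probability that some $x\in P_i$ holds and no round is successful is at most $\theta^M$.

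After the first successful round, the probability that more than $M/2$ vertices of $P_j$ fail to hold is at most $2^M\theta^{M/2}$. The total error over both values of $j$ is at most $6\cdot2^M\theta^{M/2}\le2^{-M}$.
\end{proof}

\subsection{Level 4: survival for time $e^{c|H|}$}\label{ss:l4}
Run the process on any subgraph containing $B(W,3r)$. For $1\le i\le n$ and $k\ge0$, call $(i,k)$ \emph{bad} if $\xi_{kT}$ occupies $i$ but the event of Proposition \ref{prop:block} fails during $[kT,(k+1)T]$. Say that $(i,k)$ and $(j,k')$ \emph{conflict} if $k=k'$ and $D_i\cap D_j\ne\varnothing$.

By the Markov property and independence on disjoint sets, $s$ pairwise non-conflicting sites are all bad with probability at most $2^{-Ms}$. Occupation propagates along paths with steps $(\pm1,1)$ through sites that are not bad. Suppose that $\xi_0$ occupies $i$, and that $k\ge\max(1,2|i-j|)$ has the parity of $i-j$. By Lemma \ref{lem:contour} in the Appendix,
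\begin{equation}\label{eq:perc}
\P[\text{occupation propagates from $(i,0)$ to }(j,k)]\ge1-C\Delta^5\big(2^{-M}+ke^{-n/(8\Delta)}\big).
\end{equation}
Since $\Delta\le e^{Cm^9}$ and $M=m^{10}$, we have $\Delta^52^{-M}\to0$ as $m\to\infty$.

\begin{proposition}\label{prop:two}
If $\sigma>\sigma_2$, there exist $R,c,C$ such that the process on any $R$-thick subgraph $H$ with $|H|\ge C$ satisfies
$$p_t(x,y)\ge c\qquad\text{for all }x,y\in H\text{ and }C|H|\le t\le e^{c|H|}.$$
\end{proposition}
\begin{proof}
Fix $m$ such that $C\Delta^52^{-M}\le1/4$ in \eqref{eq:perc}, and let $R=3r$. Write $H=B(W,R)$, so that $c|H|\le n\le2|H|$. Choose $i,j$ with $x\in B(w_i,R)$ and $y\in B(w_j,R)$. Choose $k$ with the parity of $i-j$ such that $t-1-kT\in[1,1+2T]$.

With probability at least $c$, the process started from $x$ fills $D_i$ at time 1. By \eqref{eq:perc}, it then occupies $j$ at time $1+kT$ with probability at least $1/2$. In that case it contains a vertex of $D_j$, and so it infects $y$ at time $t$ with probability at least $c$.
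\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Write $H=H_n$. The non-empty subsets of $H$ form an irreducible class. By the Perron--Frobenius theorem, there are a law $\nu$ on this class and $\kappa>0$ such that the process started from $\nu$ satisfies $\P[\xi_t=B]=e^{-\kappa t}\nu(B)$ for all $B\ne\varnothing$.

Let $f(A)=\nu\{B:B\cap A\ne\varnothing\}$. By duality, $e^{\kappa t}f(\xi^A_t)$ is a martingale. Proposition \ref{prop:two} gives $e^{-\kappa t}f(y)\ge c$ for $t=e^{c|H|}$ and all $y$. Hence $f\ge c$ on non-empty sets, and $\kappa\le Ce^{-c|H|}$. The martingale then gives, for $A\neq\varnothing$,
\begin{equation}\label{eq:tail}
ce^{-\kappa t}\le\P[\tau_A>t]\le Ce^{-\kappa t},\qquad\P[\tau_H>t]\ge e^{-\kappa t}.
\end{equation}
This proves the lower bound in (a). A set $B$ dies out within one unit of time with probability at least $e^{-C|B|}$. This proves the upper bound in (a). It also shows that $\nu\{|B|\le a|H|\}\le\kappa e^{Ca|H|}\to0$ for some $a>0$.

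Fix $\delta>0$, and take $K$ with $(1-a)^K\le\delta/2$. Sampling $K$ vertices uniformly, we see that for large $n$ there is a set $A_0$ with $|A_0|\le K$ and $f(A_0)\ge1-\delta$. By Proposition \ref{prop:two} and Harris' inequality, any non-empty set infects all of $A_0$ at time $C|H|$ with probability at least $c^K$.

Let $u=|H|^2$ and $t\ge u$. The probability that $\tau_H>t$ while $A_0$ is never fully infected during $[t-u,t]$ is then $o(1)$, uniformly in $t$. By optional stopping,
$$\P[\tau_H>t]\le o(1)+\frac{e^{-\kappa(t-u)}}{1-\delta}.$$
Since $\kappa u\to0$ and $\delta$ is arbitrary, this and \eqref{eq:tail} show that $\kappa\tau_H$ converges to the exponential distribution of mean 1. The upper bound in \eqref{eq:tail} gives uniform integrability, so $\kappa\E[\tau_H]\to1$. This proves (b), and (c) follows from \eqref{eq:tail}.
\end{proof}

\subsection{The infinite graph}
\begin{proof}[Proof of Theorem \ref{thm:cc}]
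By \cite[Theorem I.1.12]{Li}, complete convergence follows from two conditions:
\begin{itemize}
\item[(i)] from any initial set, almost surely on survival, every vertex is infected at arbitrarily large times;
\item[(ii)] $\lim_{\rho\to\infty}\liminf_{t\to\infty}p_t(B(o,\rho),B(o,\rho))=1$.
\end{itemize}
Any two vertices $x,y$ lie in a large $R$-thick subgraph. By Proposition \ref{prop:two}, $x$ eventually infects $y$ with probability at least $c$, uniformly in $x$ and $y$. L\'evy's zero-one law gives (i).

For (ii), fix $\delta>0$ and choose $m$ with $C\Delta^52^{-M}\le\delta$ in \eqref{eq:perc}. Take $W\ni o$ and $i$ with $w_i=o$. The ball $B=B(o,\ell+3r+3)$ does not depend on $W$, and it contains $D_j$ for $|j-i|\le2$. Start the process from $B$.

Given $t$, take an even $k\ge2$ with $(k-2)T\le t\le kT$. If occupation propagates from $(i,0)$ to $(i,k)$, its last two steps keep some vertex of $B$ infected throughout $[(k-2)T,kT]$. Letting $|W|\to\infty$ in \eqref{eq:perc}, we get $p_t(B,B)\ge1-\delta$. This proves (ii).

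Finally, assume that $|B(o,k)|\ge e^{gk}$ for all $k$, where $g>0$, and that there is local survival at $\sigma_2$. Take $\delta$ with $(1-\delta)^2e^g>1$. By Lemma \ref{lem:loc}, there are $\rho$ and $u$ such that, for each $y\sim o$,
$$\P_{\sigma_2}\big[\xi_s^{B(o,\rho)}\supseteq B(y,\rho)\text{ for some }s\le u\big]>1-\delta.$$
By continuity, this remains true at some $\sigma<\sigma_2$. Iterating along a geodesic gives $\int_0^\infty p^\sigma_s(o,y)\,ds\ge c(1-\delta)^{\dist(o,y)}$ for all $y$. The right-hand side is not square-summable, which contradicts Theorem \ref{thm:sharp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ben}]
By \eqref{eq:speed}, the probability of surviving from the root up to a fixed time $t$ is continuous in the local topology on rooted graphs with degrees at most $d$.

If $\lambda<\lambda_2$, its average over the vertices of a ball is at most $Ce^{-ct}$, by \eqref{eq:avg}. So the process on $H_\infty$ dies out, almost surely. If $\lambda>\lambda_2$, it is at least $c$ for every vertex of every large ball, by Proposition \ref{prop:two}, with $c$ independent of $t$. So the process on $H_\infty$ survives, almost surely.
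\end{proof}

\appendix
\section{Appendix -- An oriented percolation estimate}
Domination by a product measure would require a failure probability exponentially small in the dependence degree $\Delta$. We therefore run the usual contour argument \cite[Section 10]{Du}, but count only a sparse subset of the bad sites on each contour.

\begin{lemma}\label{lem:contour}
Let $n\ge2$. Assume given a random set of bad sites in $\{1,\dots,n\}\times\Z_+$, and a symmetric conflict relation in which each site conflicts with at most $\Delta$ sites, itself included. Assume that any $s$ pairwise non-conflicting sites are all bad with probability at most $q^s$.

Let $k\ge\max(1,2|i-j|)$ have the parity of $i-j$. Then, with probability at least $1-C\Delta^5(q+ke^{-n/(8\Delta)})$, there is a path from $(i,0)$ to $(j,k)$ with steps $(\pm1,1)$ in which no site before the last is bad. The constant $C$ is universal.
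\end{lemma}
\begin{proof}
We may assume that $\Delta^2q$ is small. Consider the planar graph formed by the sites $(a,b)$ of $[1,n]\times[0,k]$ with $a+b\equiv i$ modulo 2, with diagonal edges. Let $U$ be the set of sites reached from $(i,0)$. Suppose that $(j,k)\notin U$, and let $U'$ be its component in the complement of $U$.

The edges between $U$ and $U'$ form a minimal cutset. Their dual is a self-avoiding diagonal path, of length $L$ say. The points $(i,0)$ and $(j,k)$ divide the boundary of the rectangle into a right arc and a left arc, and the dual path runs from the first to the second. At each of its leftward steps it crosses an edge directed from $U$ to $U'$, whose initial site is bad.

The net displacement of the dual path to the right is at most $|i-j|$. It is positive only if the path joins the top and the bottom of the rectangle, and then $L\ge k\ge2|i-j|$. In all cases, at least $L/4$ steps go left. So at least $L/8$ bad sites lie along the path. Among them we can choose $s=\lceil L/(8\Delta)\rceil$ that are pairwise non-conflicting.

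List these sites in order along the path. Their successive differences have total length at most $CL$. Given the first site, there are thus at most $(CL/s)^{2s}\le(C\Delta)^{2s}$ choices for the others.

If the path has an endpoint on the top or the bottom, then it passes within distance $2L$ of $(i,0)$ or $(j,k)$, and there are at most $CL^2$ choices for the first site. Otherwise it joins the two vertical sides, so $L\ge n-1$ and there are at most $CkL$ choices. The probability that $(j,k)\notin U$ is therefore at most
$$\sum_{L\ge1}CL^2(C\Delta^2q)^{\lceil L/(8\Delta)\rceil}+\sum_{L\ge n-1}CkL\,(C\Delta^2q)^{\lceil L/(8\Delta)\rceil}\le C\Delta^5\big(q+ke^{-n/(8\Delta)}\big).\qedhere$$
\end{proof}

\end{document}
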